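\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{letterdef}[letterthm]{Definition}
\newtheorem{letterremark}[letterthm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
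\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Autmp}{\operatorname{Aut}_{\mathrm{mp}}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf The realization problem for outer\vspace{0.5ex}\\ automorphism groups of II$_1$ factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that the Polish groups of the form $\Out M$, with $M$ a full II$_1$ factor, do not form an analytic class, even among the closed abelian subgroups of $\cU(\ell^2)$. In particular, no Borel condition characterizes them. After stabilization, there nevertheless is an exact answer: the wreath product $G \wr S_\infty$ is of the form $\Out M$ if and only if $G$ is a centralizer in the automorphism group of some von Neumann algebra, and then $G$ itself is of the form $\Out M$. Both results rely on a structure theorem for arbitrary full II$_1$ factors: every subgroup of $\Out M$ that is close enough to the identity lifts to $\Aut M$.
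\end{abstract}

\section{Introduction and main results}

Let $M$ be a II$_1$ factor with separable predual. One says that $M$ is \emph{full} if the inner automorphisms are closed in $\Aut M$, so that the \emph{outer automorphism group} $\Out M = \Aut M / \Inn M$ is Polish. We call a Polish group \emph{realizable} if it is topologically isomorphic with $\Out M$ for such a full factor. The \emph{realization problem} asks for a description of the realizable groups.

The work on this problem has produced ever larger families of examples. It started with the compact abelian groups \cite{IPP05}, followed by the countable groups \cite{PV06,Vae07}, the compact groups \cite{FV07}, and the closed subgroups of the permutation group $S_\infty$ and the unitary groups of von Neumann algebras \cite{PV21}. Deprez \cite{Dep10} realized the centralizer of every ergodic probability measure preserving action. Vaes \cite{Vae24} proved that these \emph{centralizer groups} include the centralizers of all nonsingular actions, and hence all locally compact second countable groups. Novac and Vaes \cite{NV26} recently obtained analogous results for factors of type III$_1$.

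In this paper, we look for conditions that are both necessary and sufficient. Our first result says that there is no concrete condition of this kind. We equip the set of closed subgroups of $\cU(\ell^2)$ with the Effros Borel structure.

\begin{letterthm}\label{thm.A}
There is a Borel map $T \mapsto G_T$ from the trees on $\N$ to the closed abelian subgroups of $\cU(\ell^2)$ such that $G_T$ is realizable if and only if $T$ has no infinite branch. So the set of realizable closed subgroups of $\cU(\ell^2)$ is not analytic, and in particular not Borel.
\end{letterthm}

Thus, not all Polish groups are realizable. Moreover, realizability is not equivalent with the existence of a metric, a representation or an action satisfying Borel conditions, because any such criterion defines an analytic class.

Being the \emph{entire} centralizer of an action is a condition of a different nature, since it quantifies over all automorphisms. Our second result shows that the noncommutative version of this condition solves the realization problem up to stabilization.

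\begin{letterdef}\label{def.B}
A Polish group is a \emph{W$^*$-centralizer group} if it is isomorphic with the centralizer of a subset of $\Aut N$, where $N$ is any von Neumann algebra with separable predual.
\end{letterdef}

No invariant state or weight is assumed here. For an inclusion $Q \subset M$, we denote by $\Gal(M|Q)$ the group of automorphisms of $M$ that fix $Q$ pointwise. We write $G \wr S_\infty = G^\N \rtimes S_\infty$, with the product topology.

\begin{letterthm}\label{thm.C}
For a Polish group $G$, the following statements are equivalent.
\begin{enumerate}
\item $G$ is a W$^*$-centralizer group.
\item $G$ is isomorphic with the centralizer of a subgroup of $\Aut(P,\tau)$, for some tracial von Neumann algebra $(P,\tau)$ with separable predual.
\item There is a full II$_1$ factor $M$ with separable predual and an irreducible subfactor $Q \subset M$ such that $G \cong \Gal(M|Q)$ and $\Aut M = \Inn M \rtimes \Gal(M|Q)$.
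\item $G \wr S_\infty$ is realizable.
\end{enumerate}
So the W$^*$-centralizer groups form the largest class of realizable groups that is stable under $G \mapsto G \wr S_\infty$.
\end{letterthm}

The groups in (ii) are the centralizer groups of finite type of \cite{NV26}. The implication (ii)~$\Rightarrow$~(iii) is the II$_1$ counterpart of \cite[Theorem D]{NV26}, and we include a short proof based on \cite{IPP05,CIOS21}. For (i)~$\Rightarrow$~(ii), we transport the argument of \cite{Vae24} to free Poisson algebras. The main point is the converse (iv)~$\Rightarrow$~(i), in which nothing is known about the factor realizing $G \wr S_\infty$. For this, and for Theorem \ref{thm.A}, we need the following structure theorem.

\begin{letterthm}\label{thm.D}
Let $M$ be any full II$_1$ factor with separable predual. There is a neighborhood $V$ of the identity in $\Out M$ with the following property. For every subgroup $H \subset V$, there is a subfactor $Q \subset M$ with $Q' \cap M^\omega = \C 1$ such that the inclusion $H \hookrightarrow \Out M$ lifts to a continuous homomorphism $H \to \Gal(M|Q)$.
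\end{letterthm}

The proof is an averaging argument in the spirit of the stability theorems of \cite{GH15,DOT17} for finite and amenable groups. In our situation, $H$ need not be amenable. Instead, we use spectral gap to arrange that all the functions that have to be averaged are weakly almost periodic.

\begin{letterremark}\label{rem.E}
We record three consequences.
\begin{enumerate}
\item The group $\Aut N$ is realizable for every von Neumann algebra $N$ with separable predual.
\item A Polish group $G$ embeds into $\cU(\ell^2)$ if and only if $G^\N$ embeds into a realizable group. One implication holds because $\cU(\ell^2)$ is realizable \cite{PV21}. The other follows from Theorem \ref{thm.D}, because every neighborhood of the identity in $G^\N$ contains a copy of $G$.
\item Some realizable groups do not embed into $\cU(\ell^2)$, see Remark \ref{rem.exotic}. So the class of realizable groups is not stable under countable products, and the wreath product in Theorem \ref{thm.C} cannot be omitted.
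\end{enumerate}
We do not determine the exact complexity of the class of realizable groups. In particular, we do not know whether it is coanalytic.
\end{letterremark}

\section{Preliminaries}

We fix a free ultrafilter $\omega$ on $\N$. We freely use that a continuous bijective homomorphism between Polish groups is a homeomorphism.

\begin{lemma}\label{lem.galois}
Let $Q \subset M$ be an irreducible inclusion of II$_1$ factors with separable predual.
\begin{enumerate}
\item $\Gal(M|Q)$ is the centralizer of $\{\Ad u \mid u \in \cU(Q)\}$ in $\Aut M$.
\item If $Q' \cap M^\omega = \C 1$, then $M$ is full and $\Gal(M|Q) \to \Out M$ is a topological embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
An automorphism $\al$ commutes with $\Ad u$ if and only if $\al(u) \in \T u$. If $\tau(u) \neq 0$, this means that $\al(u) = u$, and (i) follows. In (ii), $M$ has no nontrivial central sequences and is thus full. If $\al_n \in \Gal(M|Q)$ and $\Ad w_n \circ \al_n \to \id$, the unitaries $w_n$ asymptotically commute with $Q$. So $\|w_n - \tau(w_n)1\|_2 \to 0$ and $\al_n \to \id$.
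\end{proof}

Given sets $X$ and $Y$, denote by $\cS(X,Y) \subset \ell^\infty(X \times Y)$ the uniform closure of the set of functions $(x,y) \mapsto \langle a(x),b(y) \rangle$, where $a$ and $b$ are bounded maps into a Hilbert space. Taking direct sums, tensor products and conjugates of Hilbert spaces, we see that $\cS(X,Y)$ is a unital C$^*$-algebra. When $m$ is a state on $\ell^\infty(Z)$, we write $m_z f(z)$ for $m(f)$. Taking the weak mean of $z \mapsto a(z,x)$, we find that
\begin{equation}\label{eq.S-mean}
f \in \cS(Z \times X,Y) \quad\Rightarrow\quad m_z f(z,\cdot,\cdot) \in \cS(X,Y) \; .
\end{equation}
For $f \in \cS(X,Y)$, the two iterated limits of $f(x_i,y_j)$ agree whenever they exist. So if $H$ is a discrete group and if $(s,k) \mapsto f(s^{-1}k)$ belongs to $\cS(H,H)$, then $f$ is weakly almost periodic by \cite{Gro52}. The weakly almost periodic functions on any group admit an invariant mean \cite{RN67}. Extending it, we obtain a state $m$ on $\ell^\infty(H)$ such that
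\begin{equation}\label{eq.wap}
\bigl((s,k) \mapsto f(s^{-1}k)\bigr) \in \cS(H,H) \quad\Rightarrow\quad m_k f(sk) = m_k f(k) \;\;\text{for all $s \in H$.}
\end{equation}

We finally recall the \emph{free Poisson algebra}, referring to \cite{Yan25} for details and history. Let $\Tr$ be a faithful normal semifinite trace on a von Neumann algebra $N$. Consider the full Fock space $\C \Omega \oplus \bigoplus_{k \geq 1} L^2(N)^{\ot k}$ with its left creation operators $\ell(a)$. For $a \in N \cap L^2(N)$, put
$$X(a) = \ell(a) + \ell(a^*)^* + \lambda(a) \; ,$$
where $\lambda(a)\Omega = 0$ and $\lambda(a)$ multiplies the first tensor factor on the left by $a$. These operators generate a von Neumann algebra $P$ for which $\Omega$ is a cyclic and separating trace vector. Note that
\begin{equation}\label{eq.poisson}
X(a) \Omega = a \quad\text{and}\quad X(a)X(b)\Omega = \Tr(ab)\Omega + ab + a \ot b \; .
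\end{equation}
Every $\al \in \Aut(N,\Tr)$ defines a unitary $U_\al$ on $L^2(N)$. Then $\bigoplus_k U_\al^{\ot k}$ implements the trace preserving automorphism $\widehat{\al}$ of $P$ given by $\widehat{\al}(X(a)) = X(\al(a))$.

\section{Small subgroups of $\Out M$, proof of Theorem \ref{thm.D}}

Fix a full II$_1$ factor $M$ with separable predual. By \cite[Theorem 2.1]{Con75}, there is a finite set $F = F^* \subset \cU(M)$ and a $\kappa > 0$ such that
\begin{equation}\label{eq.gap}
\|x - \tau(x)1\|_2 \leq \kappa \max_{u \in F} \|ux - xu\|_2 \quad\text{for all $x \in L^2(M)$.}
\end{equation}
Let $\mu$ be the average of the Dirac measure at $1$ and the uniform probability measure on $F$. For $\al,\be \in \Aut M$, write
$$d(\al,\be) = \max_{u \in F} \|\al(u) - \be(u)\|_2 \quad\text{and}\quad T_{\al,\be}(x) = \int \al(u) \, x \, \be(u)^* \, d\mu(u) \; .$$
Then $T_{\al,\be}$ is a positive contraction on the Hilbert space $L^2(M)$ and a contraction on $M$.

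\begin{lemma}\label{lem.ground}
If $d(\al,\be)$ is small enough, the norm of $T = T_{\al,\be}$ on $L^2(M)$ is a simple eigenvalue, with a unit eigenvector $\xi$ satisfying $\tau(\xi) > 0$. We have that $T^n(1)/\|T^n(1)\|_2 \to \xi$ in $L^4(M)$, uniformly in $\al$ and $\be$. Also, $\|\xi - 1\|_4 \to 0$ as $d(\al,\be) \to 0$.
\end{lemma}
\begin{proof}
We claim that there is a $0 < c < 1$ such that $\langle T_{\al,\be} x,x \rangle < 1-c$ whenever $d(\al,\be) \leq c$ and $x \in L^2(M)$ is a unit vector of trace zero. To prove this, we may assume that $\al = \id$. If the claim fails, we find $\be_n$ and unit vectors $x_n$ of trace zero such that $d(\id,\be_n) \to 0$ and $\|u x_n - x_n \be_n(u)\|_2 \to 0$ for all $u \in F$. Then $\|u x_n x_n^* u^* - x_n x_n^*\|_1 \to 0$. By the Powers--St{\o}rmer inequality and \eqref{eq.gap}, we get that $\| \, |x_n^*| - 1\|_2 \to 0$. So there are unitaries $v_n \in M$ with $\|x_n - v_n\|_2 \to 0$. They asymptotically commute with $F$ and satisfy $\tau(v_n) \to 0$, contradicting \eqref{eq.gap}.

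Assume that $d = d(\al,\be) \leq c$. Since $\|T(1) - 1\|_2 \leq d/2$, the claim implies that the spectral subspace of $T$ for $[1-c,1]$ is one-dimensional, with eigenvalue $\lambda \geq 1 - d/2$. The element $y = T(1) - \lambda 1$ is orthogonal to this subspace and satisfies $\|y\|_2 \leq d$ and $\|y\| \leq 2$. Therefore,
$$\|T^n(y)\|_4 \leq \|T^n(y)\|_2^{1/2} \, \|T^n(y)\|^{1/2} \leq (2d)^{1/2} (1-c)^{n/2} \; .$$
For small $d$, we have $\lambda \geq (1-c)^{1/4}$ and thus
$$\|\lambda^{-n-1}T^{n+1}(1) - \lambda^{-n}T^n(1)\|_4 \leq \lambda^{-1} (2d)^{1/2}(1-c)^{n/4} \; .$$
So $\lambda^{-n}T^n(1)$ converges in $L^4(M)$, uniformly in $\al$ and $\be$, to a vector at distance $O(d^{1/2})$ from $1$. This vector is the orthogonal projection of $1$ onto the eigenspace. Normalizing it, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.D}]
Let $V$ be the image in $\Out M$ of the open set $\{\al \mid d(\al,\id) < \eps\}$. We prove that $V$ has the required property if $\eps$ is small enough. We write $o(1)$ for quantities that tend to zero with $\eps$, uniformly in all data other than $M$ and $F$.

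Let $H \subset V$ be a subgroup. Choose lifts $\al_g \in \Aut M$ of the elements $g \in H$, with $d(\al_g,\id) < \eps$ and $\al_e = \id$. Write $T_{g,h} = T_{\al_g,\al_h}$ and denote by $\xi(g,h)$ the vector given by Lemma \ref{lem.ground}. Then $\xi(h,g) = \xi(g,h)^*$ and $\|\xi(g,h) - 1\|_4 = o(1)$. We view $H$ as a discrete group and fix a state $m$ on $\ell^\infty(H)$ satisfying \eqref{eq.wap}.

{\bf Step 1.} \emph{For every set $X$, all maps $g,h : X \to H$ and every bounded map $a : X \to L^2(M)$, the function
\begin{equation}\label{eq.stable}
(x,k) \mapsto \tau\bigl(a(x) \, \xi(g(x),k) \, \xi(k,h(x))\bigr)
\end{equation}
belongs to $\cS(X,H)$.}

By Lemma \ref{lem.ground}, $\xi(g,h)$ is the uniform $L^4$-limit of
$$r_n(g,h)^{-1/2} \int \al_g(w)\al_h(w)^* \, d\mu^{*n}(w) \;\; , \quad\text{where}\;\; r_n(g,h) = \int \langle \al_g(w),\al_h(w)\rangle \, d\mu^{*2n}(w) \; .$$
For fixed $n$, the function $r_n$ belongs to $\cS(H,H)$ and $r_n(g,h) \geq \langle T_{g,h}(1),1\rangle^{2n} \geq 4^{-n}$. So also $r_n^{-1/2} \in \cS(H,H)$. By H\"{o}lder's inequality, it now suffices to observe that for all $w,w' \in \cU(M)$,
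$$\tau\bigl(a(x) \al_{g(x)}(w) \al_k(w^* w') \al_{h(x)}(w')^*\bigr) = \bigl\langle \al_{h(x)}(w')^* a(x) \al_{g(x)}(w) \, , \, \al_k(w'^* w) \bigr\rangle \; .$$

{\bf Step 2.} \emph{There is an antisymmetric real function $c \in \cS(H,H)$ with $c = o(1)$ such that $\zeta(g,h) = e^{-ic(g,h)}\xi(g,h)$ has the following property. For every $s \in H$ and every lift $\theta \in \Aut M$ of $s$, there are unitaries $v_g = v_g(\theta) \in M$, unique up to one common scalar, such that
\begin{equation}\label{eq.equivariant}
\al_{sg} = \Ad v_g \circ \theta \circ \al_g \quad\text{and}\quad \zeta(sg,sh) = v_g \, \theta(\zeta(g,h)) \, v_h^* \quad\text{for all $g,h \in H$.}
\end{equation}}

Choose any unitaries $v_g$ satisfying the first equation. The unitary operator $x \mapsto v_g \theta(x) v_h^*$ intertwines $T_{g,h}$ with $T_{sg,sh}$. Hence,
\begin{equation}\label{eq.phase}
\xi(sg,sh) = z(g,h) \, v_g \, \theta(\xi(g,h)) \, v_h^* \quad\text{with}\;\; z(g,h) = \overline{z(h,g)} \in \T \; .
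\end{equation}
Put $t(g,h,k) = \tau(\xi(g,h)\xi(h,k)\xi(k,g)) = 1 + o(1)$ and let $b(g,h,k) = o(1)$ be its argument. Then $b$ is invariant under cyclic permutations and changes sign under transpositions. By Step 1 and functional calculus, $b \in \cS(H^2,H)$. Define
$$D(g,h,k,l) = b(g,h,k) - b(g,h,l) - b(h,k,l) - b(k,g,l) \; .$$
By \eqref{eq.phase}, we have $t(sg,sh,sk) = z(g,h)z(h,k)z(k,g) \, t(g,h,k)$. These scalars cancel in $e^{iD}$. Since $D = o(1)$, it follows that $D$ is invariant under the diagonal left translation action of $H$. In particular, $D(g,h,k,s^{-1}l) = D(sg,sh,sk,l)$, which belongs to $\cS(H,H)$ as a function of $(s,l)$. By \eqref{eq.wap}, the function $m_l D(g,h,k,l)$ on $H^3$ is translation invariant as well.

Put $c(g,h) = m_l \, b(l,g,h)$, which belongs to $\cS(H,H)$ by \eqref{eq.S-mean}. The argument of $\tau(\zeta(g,h)\zeta(h,k)\zeta(k,g))$ equals $m_l D(g,h,k,l)$ and is thus translation invariant. So $\zeta$ satisfies \eqref{eq.phase} with scalars $z'$ for which $z'(g,h)z'(h,k)z'(k,g) = 1$. Replacing $v_g$ by $z'(g,e)v_g$, we get \eqref{eq.equivariant}. Uniqueness holds because $\zeta(g,h) \neq 0$.

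{\bf Step 3.} \emph{Construction of an action of $H$.}

Define $K(g,h) \in L^2(M)$ as the weak mean $K(g,h) = m_k \, \zeta(g,k)\zeta(k,h)$. Then $\|K(g,h) - 1\|_2 = o(1)$. Fix $a \in L^2(M)$ and $g,h \in H$, and put $f(k) = \tau(a \zeta(g,k)\zeta(k,h))$. By \eqref{eq.equivariant},
$$f(s^{-1}k) = \tau\bigl(a_s \, \zeta(sg,k)\zeta(k,sh)\bigr) \quad\text{with}\;\; a_s = v_h(\al_s) \, \al_s(a) \, v_g(\al_s)^* \; .$$
This function of $(s,k)$ belongs to $\cS(H,H)$, by Step 1 and because $c \in \cS(H,H)$. So \eqref{eq.wap} applies to $f$, and we conclude that
\begin{equation}\label{eq.K}
K(sg,sh) = v_g(\theta) \, \theta(K(g,h)) \, v_h(\theta)^* \quad\text{for every lift $\theta$ of $s \in H$.}
\end{equation}
For all finite families $x_g \in M$, we have $\sum_{g,h} \tau(x_g^* K(g,h) x_h) = m_k \|\sum_h \zeta(k,h)x_h\|_2^2$. So there is a Hilbert space $\cH$ with a normal right $M$-action, generated by vectors $(\eta_g)_{g \in H}$ satisfying
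$$\langle \eta_h x,\eta_g y \rangle = \tau(y^* K(g,h) x) \quad\text{for all $x,y \in M$.}$$
Note that $\|\eta_g - \eta_h\| = o(1)$. By \eqref{eq.K}, the formula $U_\theta(\eta_g x) = \eta_{sg} \, v_g(\theta) \, \theta(x)$ defines a unitary on $\cH$, and $U_\theta(\eta x) = U_\theta(\eta)\theta(x)$ for all $\eta \in \cH$. By the uniqueness in Step 2, $U_\theta U_{\theta'}$ is a multiple of $U_{\theta\theta'}$, and $U_{\Ad w}$ is a multiple of right multiplication by $w^*$.

Let $N$ be the commutant of the right $M$-action on $\cH$, with its canonical semifinite trace $\Tr$. We have proven that $\si_s = \Ad U_\theta$ is a well defined trace preserving action of $H$ on $N$.

{\bf Step 4.} \emph{Construction of $Q$.}

Put $q_0 = 1_{[1/2,\infty)}(K(e,e))$ and define the right $M$-linear partial isometry
$$W : L^2(M) \to \cH : W(x) = \eta_e \, K(e,e)^{-1/2} q_0 \, x \; .$$
Then $W^*W = q_0$, $\|1-q_0\|_2 = o(1)$ and $\|W(1) - \eta_e\| = o(1)$. Take $s \in H$ and $\theta = \al_s$. Since $v_e(\theta)$ is a scalar, we may assume that $U_\theta \eta_e = \eta_s$. The right $M$-linear partial isometry $W_s = U_\theta \circ W \circ \theta^{-1}$ thus satisfies $\|W_s(1) - W(1)\| = o(1)$. Because $\si_s(WuW^*) = W_s \al_s(u) W_s^*$, we get that
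$$\|\si_s(WuW^*) - WuW^*\|_{2,\Tr} = o(1) \quad\text{for all $s \in H$ and $u \in F \cup \{1\}$.}$$
Let $y_u$ be the element of minimal $2$-norm in the closed convex hull of the $\si$-orbit of $WuW^*$. It is a $\si$-invariant contraction with $\|y_u - WuW^*\|_{2,\Tr} = o(1)$. Then $p = 1_{[1/2,1]}(y_1)$ is a $\si$-invariant projection with $\|p - WW^*\|_{2,\Tr} = o(1)$.

So $P = pNp$ is a II$_1$ factor and a finite amplification of $M$. Its fixed point algebra $Q_0 = P^\si$ contains the elements $p y_u p$. For every contraction $x \in P$, we apply \eqref{eq.gap} to $W^* x W \in M$ and find that
$$\|x - \tau(W^*xW)p\|_{2,\Tr} \leq \kappa \max_{u \in F} \|[x,p y_u p]\|_{2,\Tr} + o(1) \; .$$
Write $A = Q_0' \cap P^\omega$ and use the normalized trace $\tau$ of $P$. If $\eps$ is small enough, it follows that every projection in $A$ has trace less than $1/4$ or more than $3/4$. The projections of the first kind are then stable under suprema. Let $q$ be the complement of the largest one. Then $q$ is a minimal projection of $A$, and it is dominated by every projection in $A$ of trace more than $3/4$.

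We check that $q \in P$ (cf.\ \cite[Lemma 2.7]{Ioa12}). Represent $q$ by projections $q_n \in P$, with weak limit $a = E_P(q)$ along $\omega$. Choose indices $k_n$ such that $q_{k_n}$ asymptotically commutes with $Q_0$, $\tau(q_{k_n}) \to \tau(q)$ and $|\tau(q_n q_{k_n}) - \tau(q_n a)| \to 0$. Then $(q_{k_n})_n$ is a projection in $A$ with the same trace as $q$, so that it equals $q$. Hence $\tau(q) = \tau(qa) = \|a\|_2^2$ and $q = a \in P$. By uniqueness, $q$ is $\si$-invariant. So $q$ is a central projection of $Q_0$ and $(Q_0 q)' \cap (qPq)^\omega = \C q$. In particular, $Q_0 q$ is a II$_1$ factor.

Since $\Tr(q) > 1/2$, we can choose a projection $r \in M_2(\C) \ot Q_0 q$ such that the right $M$-module $r(\C^2 \ot \cH)$ has dimension one. We identify this module with $L^2(M)$. Then $Q = r(M_2(\C) \ot Q_0 q)r$ becomes a subfactor of $M$ with $Q' \cap M^\omega = \C 1$. The restriction of $1 \ot U_\theta$ to $L^2(M)$ commutes with $Q$ and has the form $x \mapsto w\theta(x)$ with $w \in \cU(M)$. This means that $\Ad w \circ \theta \in \Gal(M|Q)$. So $H$ lies in the image of $\Gal(M|Q)$, and the theorem follows from Lemma \ref{lem.galois}(ii).
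\end{proof}

\section{W$^*$-centralizer groups, proof of Theorem \ref{thm.C}}

In this section, all von Neumann algebras have separable predual. We start with a noncommutative version of \cite[Lemma 3.1]{Vae24}, from which we take the idea of isolating the first level of the Fock space by a weak limit.

\begin{lemma}\label{lem.poisson}
Let $P$ be the free Poisson algebra of $(N,\Tr)$. Assume that $\Lambda < \Aut(N,\Tr)$ contains a sequence $\be_n$ such that $U_{\be_n} \to \frac{1}{2} \cdot \id$ weakly. Then $\al \mapsto \widehat{\al}$ is a topological isomorphism of the centralizer of $\Lambda$ in $\Aut(N,\Tr)$ onto the centralizer of $\widehat{\Lambda}$ in $\Aut(P,\tau)$.
\end{lemma}
\begin{proof}
Let $\vphi \in \Aut(P,\tau)$ commute with $\widehat{\Lambda}$. The associated unitary commutes with the weak limit of $\bigoplus_k U_{\be_n}^{\ot k}$, which equals $2^{-k}$ on the $k$-th level. So it commutes with the projection $p_1$ onto $L^2(N)$ and restricts to a unitary $U$ on $L^2(N)$.

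Write $\mathfrak{n} = N \cap L^2(N)$ and take $b \in \mathfrak{n}$. By \eqref{eq.poisson}, the compression by $p_1$ of right multiplication by $X(b)$ is right multiplication by $b$. So if $x \in P$ and $x\Omega \in L^2(N)$, then $p_1 x p_1 (b) = (x\Omega) b$. We apply this to $x = \vphi(X(a))$ with $a \in \mathfrak{n}$, and find that left multiplication by the vector $U(a)$ is the bounded operator $UaU^*$. Thus $U(a) \in \mathfrak{n}$ and $UaU^* = U(a)$. The same holds for $U^*$. So $\al = \Ad U$ is an automorphism of $N$ that maps $\mathfrak{n}$ onto $\mathfrak{n}$ and preserves the $2$-norm. Then $\al \in \Aut(N,\Tr)$, $\vphi = \widehat{\al}$ and $\al$ commutes with $\Lambda$. By construction, $\al$ depends continuously on $\vphi$.
\end{proof}

\begin{proposition}\label{prop.realize}
Let $(P,\tau)$ be a tracial von Neumann algebra and let $G$ be the centralizer of a subgroup $\Lambda < \Aut(P,\tau)$. Then $G$ satisfies statement (iii) of Theorem \ref{thm.C}.
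\end{proposition}
\begin{proof}
Choose a dense sequence $(\lambda_n)_{n \in \Z}$ in $\Lambda$. On $P^{\ot \Z}$, consider the shift, the flip of two adjacent tensor factors, and $\bigotimes_n \lambda_n$. A trace preserving automorphism that commutes with the first two commutes with all finitely supported permutations. It then preserves each tensor factor, which is the fixed point algebra of a point stabilizer, and thus has the form $\al^{\ot \Z}$. It commutes with the third if and only if $\al \in G$. So we may assume that $\Lambda$ has three generators.

By \cite{CIOS23} (see \cite[Section 3]{CDD22} for this formulation), there is an icc property~(T) group $\Gamma$ with trivial abelianization and trivial outer automorphism group that is a regular wreath-like product of a nontrivial abelian group $A$ and an icc hyperbolic group $B$. This means that there is an extension $1 \to \bigoplus_B A \to \Gamma \to B \to 1$ in which conjugation permutes the copies of $A$ by left translation. By \cite[Theorem 1.3]{CIOS21}, every automorphism of $Q = L\Gamma$ is, up to an inner automorphism, given by a character and an automorphism of $\Gamma$. So $\Out Q$ is trivial.

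By \cite[Theorem 6.14 and Proposition 4.33]{DGO11}, $B$ has a malnormal free subgroup of rank four. Lift it to a subgroup $\Sigma < \Gamma$. A nontrivial element of $\Sigma$ preserves no nonempty finite subset of $B$, and so commutes with no nontrivial element of $\bigoplus_B A$. Therefore, $\Sigma$ is malnormal in $\Gamma$. Choose a surjection $\Sigma \to \Lambda$ with nontrivial kernel $\Sigma_0$ and define
$$M_1 = P \rtimes \Sigma \quad\text{and}\quad M = M_1 *_{L\Sigma} Q \; .$$

We first prove that $\Gal(M|Q) \cong G$. Let $g_n \to \infty$ in $\Sigma_0$. For $a,b \in M_1$, the sequence $E_{L\Sigma}(a u_{g_n} b)$ tends to zero weakly. By malnormality, $\|E_{L\Sigma}(x E_{L\Sigma}(a u_{g_n} b) y)\|_2 \to 0$ for all $x,y \in Q \ominus L\Sigma$. Using reduced words, we get that $\|E_{M_1}(v u_{g_n} w)\|_2 \to 0$ for all $v,w \in M \ominus M_1$. So $(L\Sigma_0)' \cap M \subset M_1$. Since the conjugation action of $\Sigma_0$ on $\Sigma \setminus \{e\}$ has infinite orbits, $(L\Sigma_0)' \cap M = P$. Every element of $\Gal(M|Q)$ thus restricts to an element of $G$. Conversely, every $\al \in G$ extends uniquely to an element $(\al \rtimes \id) * \id$ of $\Gal(M|Q)$.

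We use the notation $\prec$ for Popa's intertwining-by-bimodules, and the following two results.
\begin{enumerate}[label=(\alph*)]
\item A property~(T) subfactor of $M$ intertwines into $M_1$ or into $Q$ \cite[Theorem 4.3]{IPP05}.
\item If $Q_1 \subset Q$ and $Q_1 \not\prec_Q L\Sigma$, then every $x \in M$ with $Q_1 x \subset xQ$ belongs to $Q$, and the same holds in amplifications \cite[Theorem 1.1]{IPP05}.
\end{enumerate}
Since $\Sigma$ has the Haagerup property, (b) applies whenever $Q_1$ is a II$_1$ factor with property~(T). In particular, $Q' \cap M = \C 1$. By property~(T), $Q' \cap M^\omega = \C 1$. In view of Lemma \ref{lem.galois}(ii) and the triviality of $\Out Q$, it only remains to prove that $\theta(Q)$ is unitarily conjugate to $Q$ for every $\theta \in \Aut M$.

Put $Q_1 = \theta(Q)$. Since $P' \cap M \supset L\Sigma_0$ is diffuse and $Q_1' \cap M = \C 1$, we get from \cite[Lemma 3.5]{Vae07} that $Q_1 \not\prec_M P$. If $Q_1 \prec_M M_1$, then \cite[Remark 3.8]{Vae07} provides an embedding $\psi$ of $Q_1$ into an amplification of $M_1$ such that $\psi(Q_1) \not\prec_{M_1} P$. This is impossible: by property~(T), the Haagerup multipliers of $P \rtimes \Sigma$ converge uniformly on the unit ball of $\psi(Q_1)$, so that the Fourier coefficients of a sequence of unitaries in $\psi(Q_1)$ cannot all tend to zero.

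By (a), we thus find an embedding $\psi : Q_1 \to p(M_n(\C) \ot Q)p$ and a nonzero partial isometry $v \in (M_{1,n}(\C) \ot M)p$ with $xv = v\psi(x)$ for all $x \in Q_1$. By irreducibility, $vv^* = 1$. By (b), $v^*v \in M_n(\C) \ot Q$. Since $Q$ is a factor, it follows that $Q_1$ can be unitarily conjugated into $Q$. So assume that $\theta(Q) \subset Q$. Applying the same argument to $\theta^{-1}$, we find $w \in \cU(M)$ with $Q \subset \theta^{-1}(Q) \subset wQw^*$. By (b), $w \in Q$, so that $\theta(Q) = Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
(i) $\Rightarrow$ (ii). Let $G$ be the centralizer of $\Lambda \subset \Aut N$. We follow \cite{Vae24}, replacing the Maharam extension by the continuous core $(\widetilde{N},\Tr)$ with its trace scaling flow $(\theta_s)_{s \in \R}$. Every $\al \in \Aut N$ has a unique trace preserving extension $\widetilde{\al}$ that commutes with $\theta$, see \cite{HS90}. Let $\gamma$ be the measure $e^{-t}dt$ on $\R$ and put $N_1 = \widetilde{N} \ovt L^\infty(\R,\gamma)$. Let $\rho_s$ be the translation for which $\theta_s \ot \rho_s$ is trace preserving. Denote by $\Lambda_1$ the group generated by
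$$\widetilde{\lambda} \ot \id \;\; (\lambda \in \Lambda) \;\; , \quad \theta_s \ot \rho_s \;\; (s \in \R) \quad\text{and}\quad \id \ot \Autmp(\R,\gamma) \; .$$
Let $\vphi$ be a trace preserving automorphism of $N_1$ that commutes with $\Lambda_1$. It restricts to an automorphism $\be$ of $\widetilde{N}$, the fixed point algebra of $\id \ot \Autmp(\R,\gamma)$. On the center $\mathcal{Z}(\widetilde{N}) \ovt L^\infty(\R)$, the automorphism $(\be^{-1} \ot \id) \circ \vphi$ is given by a measurable field of nonsingular transformations of $\R$. Almost all of them commute with a countable dense subgroup of $\Autmp(\R,\gamma)$ and are therefore trivial. So $\vphi = \be \ot \id$. Then $\be$ preserves $\Tr$ and commutes with $\theta$, so that $\be = \widetilde{\al}$, with $\al \in G$.

We have proven that restriction to $N$ is an isomorphism of the centralizer of $\Lambda_1$ onto $G$. By \cite[Lemma 3.2]{Vae24}, $\Autmp(\R,\gamma)$ contains a sequence that tends weakly to $\frac{1}{2} \cdot \id$ on $L^2(\R,\gamma)$. So (ii) follows from Lemma \ref{lem.poisson}.

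(ii) $\Rightarrow$ (iii) is Proposition \ref{prop.realize}.

(iii) $\Rightarrow$ (iv). By Lemma \ref{lem.galois}(i), $G$ is the centralizer of a subgroup $\Lambda < \Aut M$. The centralizer of the diagonal copy of $\Lambda$ in $\Aut(M \ovt \ell^\infty(\N)) = (\Aut M) \wr S_\infty$ equals $G \wr S_\infty$. This group thus satisfies (i), and hence (iii).

(iv) $\Rightarrow$ (i). Identify $\Out M$ with $W = G \wr S_\infty$. For $A \subset \N$, consider the subgroup $W_A = G^A \rtimes \Sym(A)$. Every neighborhood of the identity contains $W_{[n,\infty)}$ for $n$ large enough. By Theorem \ref{thm.D}, we find $n$, a subfactor $Q$ with $Q' \cap M^\omega = \C 1$ and a continuous lift $\si : W_{[n,\infty)} \to \Gal(M|Q)$. For $A \subset [n,\infty)$, denote by $M_A \supset Q$ the fixed point algebra of $\si(W_A)$. Because $\si$ is continuous,
\begin{equation}\label{eq.exhaust}
\lim_{k \to \infty} \|x - E_{M_{[k,\infty)}}(x)\|_2 = 0 \quad\text{for all $x \in M$.}
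\end{equation}
Fix an infinite and co-infinite set $A \subset [n,\infty)$. We claim that $\Gal(M|M_A) = \si(W_A)$. For $k \geq n$, choose a permutation $s_k$ that exchanges $A \cap [0,k)$ with a subset of $[k,\infty) \setminus A$ and fixes all other points. Then $s_k \in W_{[n,\infty)}$ and $s_k(A) \subset [k,\infty)$.

Take $\vphi \in \Gal(M|M_A)$ and let $w = (g,\pi) \in W$ be its class. The automorphism $\si_{s_k} \vphi \si_{s_k}^{-1}$ fixes $M_{s_k(A)} \supset M_{[k,\infty)}$ pointwise. By \eqref{eq.exhaust}, it tends to the identity, so that $s_k w s_k^{-1} \to e$. If $i \notin A$, then $s_k(i) = i$ for all $k > i$. It follows that $\pi(i) = i$ and $g_i = e$. So $w \in W_A$, and $\vphi = \si_w$ by Lemma \ref{lem.galois}(ii). The claim is proven.

The centralizer of $\Sym(A)$ in $W_A$ is the diagonal copy of $G$. By the claim and Lemma \ref{lem.galois}(i), $G$ is thus isomorphic with the centralizer of $\Ad \cU(M_A) \cup \si(\Sym(A))$ in $\Aut M$.
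\end{proof}

\section{Groups of coboundaries, proof of Theorem \ref{thm.A}}

We first construct an abelian Polish group $K$ with a proper closed subgroup $B$ such that every action of $B$ on a II$_1$ factor extends to $K$. This will imply that $B$ is not a retract of any group $\Gal(M|Q)$. We then associate to every tree a group that has $B$ as a retract if the tree has an infinite branch, and that is a W$^*$-centralizer group otherwise. All groups $L^0(Z,A)$ of measurable maps carry the topology of convergence in measure.

Let $\Gamma$ be a torsion-free cocompact lattice in $\operatorname{SL}_3(\mathbb{Q}_3)$. It has property~(T) and acts freely on the Bruhat--Tits building, which is contractible and $2$-dimensional. The Euler characteristic of the quotient is $16/3$ times its number of vertices, so that $H^2(\Gamma,\R) \neq 0$. Collapsing a maximal tree in the quotient, we get a finite presentation $\Gamma = \langle S \mid R \rangle$ whose Cayley $2$-complex $\Delta$ is contractible. Denote by $\F$ the free group on $S$.

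Fix a free ergodic probability measure preserving action of $\Gamma$ on $X$. The measured $2$-complex $Y = (X \times \Delta)/\Gamma$ has vertices $Y_0 = X$, edges $Y_1 = S \times X$ and faces $Y_2 = R \times X$. Its connected components are copies of $\Delta$. Put $C^k = L^0(Y_k,\Z)$ and denote by $d : C^k \to C^{k+1}$ the coboundary maps. An element $c \in C^1$ is the same as a cocycle $c : \F \times X \to \Z$, and $dc$ is its restriction to $R \times X$. We define
$$K = C^2 \quad\text{and}\quad B = d(C^1) \; .$$
The first half of the next proof is an approximate version of the local rigidity argument for cocycles of property~(T) groups, see \cite[Section 5.6]{Fur09}.

\begin{lemma}\label{lem.closed}
The subgroup $B < K$ is closed and proper.
\end{lemma}
\begin{proof}
For a real valued $1$-cochain $c$, put $\|c\| = \sum_{s \in S} \int_X \min\{1,|c(s,x)|\} \, dx$ and $\delta(c) = \inf \|c - df\|$, where $f$ runs over $L^0(X,\R)$. We claim that $dc_n \to 0$ implies $\delta(c_n) \to 0$.

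Assume the contrary and take $\eps > 0$ small. After passing to a subsequence, $\delta(c_n) \geq \eps$. Since $t \mapsto \delta(tc_n)$ is continuous, we may multiply $c_n$ by a scalar in $[0,1]$ and add a coboundary, so that $\delta(c_n) = \eps$ and $\|c_n\| \leq 2\eps$. Let $\pi_n$ be the representation of $\F$ on $L^2(X \times \R)$ given by the action $w \cdot (x,t) = (w \cdot x,t + c_n(w,x))$. Put $\phi_t = 1_{[t,t+1]}$ and $\xi = 1 \ot \phi_0$. Then $\|\pi_n(s)\xi - \xi\|^2 \leq 4\eps$ for all $s \in S$.

If $w \in \F$ is trivial in $\Gamma$, then $c_n(w,\cdot) \to 0$. So after passing to a subsequence, the functions $w \mapsto \langle \pi_n(w)\xi,\xi\rangle$ converge to a positive definite function on $\Gamma$. If $\eps$ is small enough, property~(T) gives an invariant vector in its GNS representation at distance at most $1/20$ from the cyclic vector. Approximating this vector by linear combinations of the orbit of the cyclic vector, we find $\xi_n \in L^2(X \times \R)$ such that
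$$\limsup_n \|\xi_n - \xi\| \leq 1/20 \quad\text{and}\quad \|\pi_n(s)\xi_n - \xi_n\| \to 0 \;\;\text{for all $s \in S$.}$$
View $\xi_n$ as a map from $X$ to $L^2(\R)$. Let $r_n(x)$ be the distance from $\xi_n(x)$ to $\{\phi_t \mid t \in \R\}$. The functions $r_n \in L^2(X)$ are asymptotically invariant, and hence asymptotically constant by property~(T) and ergodicity. So $r_n < 1/10$ on sets whose measure tends to one.

When $h \in L^2(\R)$ and $\|h - \phi_{t_0}\| < 1/10$, the function $t \mapsto (\operatorname{Re}\langle h,\phi_t\rangle - 1/2)_+$ is supported in $[t_0-1,t_0+1]$ and dominates $(2/5 - |t-t_0|)_+$. Its barycenter $\be(h) \in \R$ thus depends uniformly continuously on $h$, and $\be$ is equivariant for translations. Putting $f_n(x) = \be(\xi_n(x))$ where this is defined, and $f_n(x) = 0$ elsewhere, we get that $c_n - df_n \to 0$. This contradicts $\delta(c_n) = \eps$ and proves the claim.

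Now let $c_n \in C^1$ with $dc_n \to 0$, and take real $f_n$ with $c_n - df_n \to 0$. The functions $\exp(2\pi i f_n)$ are asymptotically invariant, and hence asymptotically constant. After adding constants and rounding, we may thus assume that $f_n \in C^0$. So $d : C^1/\ker d \to B$ is a homeomorphism. Then $B$ is Polish and hence closed.

To prove that $B \neq K$, take $k \in \Z^R$ representing a nonzero class in $H^2(\Gamma,\R)$. View $k$ as an element of $K$ that is constant in the variable $x \in X$. Assume that $k = dc$. On the kernel $\F_0$ of $\F \to \Gamma$, the cocycle $c$ is then given by a conjugation invariant homomorphism $\chi : \F_0 \to \Z$. By the choice of $k$, $\chi$ does not extend to a homomorphism $\F \to \R$. So the central extension $\F/\ker\chi$ of $\Gamma$ has finite abelianization. By \cite[Theorem 1.7.11]{BHV08}, it has property~(T). Since $c$ is a $\Z$-valued cocycle for this group, it is a coboundary by \cite[Theorem 9.1.1]{Zim84}. As $\F_0$ acts trivially on $X$, we reach the contradiction $\chi = 0$.
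\end{proof}

A \emph{chain} on a set $Z$ is a map $a : Z \to \T$ that equals $1$ outside a finite set, its support. For $f : Z \to \Z$, write $\langle f,a \rangle = \prod_z a(z)^{f(z)}$. When $Z$ and $\Omega$ are standard finite measure spaces, we call a measurable family of chains $(a_\nu)_{\nu \in \Omega}$ \emph{nonsingular} if every null set of $Z$ is disjoint from the support of almost every $a_\nu$. Such a family defines a continuous homomorphism $L^0(Z,\Z) \to L^0(\Omega,\T)$. The converse is a variant of theorems of Kwapie\'{n} \cite{Kwa73} and Solecki \cite{Sol14}.

\begin{lemma}\label{lem.chains}
If $Z$ is nonatomic, every continuous homomorphism $u : L^0(Z,\Z) \to L^0(\Omega,\T)$ has the form $u(f)(\nu) = \langle f,a_\nu\rangle$ for an essentially unique nonsingular family of chains.
\end{lemma}
\begin{proof}
We may assume that $Z = \{0,1\}^\N$ with the uniform measure. For $U \subset Z$, let $\Omega_U$ be the essentially smallest set outside of which all $u(f)$, $f \in L^0(U,\Z)$, are equal to $1$. Note that $\Omega_{U \cup U'} = \Omega_U \cup \Omega_{U'}$. Given $\eps > 0$, take a dyadic $\delta > 0$ such that $\|u(f) - 1\|_2 \leq \eps$ whenever the support of $f$ has measure at most $\delta$. The element of minimal $2$-norm in the closed convex hull of the group $u(L^0(U,\Z))$ is $1 - 1_{\Omega_U}$. So $\Omega_U$ has measure at most $\eps^2$ when $U$ has measure at most $\delta$.

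Let $n_j(\nu)$ be the number of cylinders $C$ of length $j$ with $\nu \in \Omega_C$. It is nondecreasing in $j$. Taking for $U$ the union of $\delta 2^j$ randomly chosen cylinders of length $j$, we get that $\int_\Omega (1 - (1-\delta)^{n_j}) \leq \eps^2$ for all large $j$. Since $\eps$ is arbitrary, $\sup_j n_j < \infty$ a.e. So for a.e.\ $\nu$, there is a finite set $Z_\nu$ such that a cylinder $C$ meets $Z_\nu$ if and only if $\nu \in \Omega_C$.

For $z \in Z_\nu$, put $a_\nu(z) = u(1_C)(\nu)$, where $C$ is any cylinder with $C \cap Z_\nu = \{z\}$. An open set of measure at most $\delta$ meets $Z_\nu$ only for $\nu$ in a set of measure at most $\eps^2$, so that this family is nonsingular. The required formula holds for locally constant $f$, and then for all $f$ by continuity. Uniqueness follows by evaluating on cylinders.
\end{proof}

\begin{proposition}\label{prop.no-retract}
Let $Q \subset M$ be an inclusion of II$_1$ factors with separable predual. Every continuous homomorphism $\si : B \to \Gal(M|Q)$ extends to a continuous homomorphism $\overline{\si} : K \to \Gal(M|Q)$. There is no continuous homomorphism $r : \Gal(M|Q) \to B$ with $r \circ \si = \id$.
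\end{proposition}
\begin{proof}
We first observe that every continuous homomorphism $u : B \to L^0(\Omega,\T)$ has a \emph{unique} continuous extension to $K$. By Lemma \ref{lem.chains}, $u \circ d$ is given by chains $z_\nu$ on $Y_1$. Since $d \circ d = 0$, almost every $z_\nu$ is a cycle. Because $\Delta$ is contractible and $2$-dimensional, there is a unique chain $a_\nu$ on $Y_2$ with $\partial a_\nu = z_\nu$. This family is measurable. It is nonsingular because $a_\nu$ is supported in the components of $Y$ that meet the support of $z_\nu$. So it defines an extension of $u$, which is unique by Lemma \ref{lem.chains} and the injectivity of $\partial$.

Let $\pi$ be the representation of $B$ on $L^2(M)$ given by $\si$. Write $\pi(B)'' = L^\infty(\Omega)$. By the first paragraph, $\pi$ extends to the continuous representation of $K$ given by $\pi(k)(\nu) = \langle k,a_\nu \rangle$. We prove that $\pi(k)$ normalizes $M$.

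Call a Borel set of edges $E \subset Y_1$ \emph{sparse} if the graph spanned by $E$ has finite components. Put $B_E = \{dc \mid c \in C^1 , c|_E = 0\}$ and let $M_E \supset Q$ be the fixed point algebra of $\si(B_E)$. Then $\pi(B_E)''$ consists of the functions in $L^\infty(\Omega)$ that only depend on the restriction of $z_\nu$ to $Y_1 \setminus E$. Also, $L^2(M_E)$ is the spectral subspace of the set of $\nu$ for which $z_\nu$ is supported in $E$.

Fix $k \in K$ and a sparse set $E$. Choose a Borel spanning forest of $E$. Every other edge $e \in E$ closes a unique cycle in this forest, and this cycle bounds a unique integral $2$-chain. Let $c(e)$ be the value of $k$ on that $2$-chain, and put $c = 0$ on all remaining edges of $Y$. Then $\langle k - dc,a \rangle = 1$ for every chain $a$ whose boundary is supported in $E$. So $\langle k - dc,a_\nu\rangle$ only depends on the restriction of $z_\nu$ to $Y_1 \setminus E$. This means that $\pi(k - dc)$ belongs to $\pi(B_E)''$ and thus commutes with $M_E$. We conclude that
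\begin{equation}\label{eq.glue}
\pi(k) \, x \, \pi(k)^* = \si_{dc}(x) \in M \quad\text{for all $x \in M_E$.}
\end{equation}

For every $n$, there is a countable Borel partition of $Y_1$ such that distinct edges in the same class lie at distance more than $n$, see \cite[Section 4]{KST99}. The union of any $n$ classes is sparse, since it contains no connected subgraph with $n+1$ edges. We thus find countably many sparse sets such that every finite subset of $Y_1$ is contained in one of them. It follows that the subspaces $L^2(M_E)$ span a dense subspace of $L^2(M)$, so that the $M_E$ generate $M$. By \eqref{eq.glue}, $\overline{\si}_k = \Ad \pi(k)$ defines the required extension.

If $r$ exists, then $k \mapsto \exp(i(k - r(\overline{\si}_k)))$ is a continuous homomorphism $K \to L^0(Y_2,\T)$ that is trivial on $B$. By the uniqueness in the first paragraph, it is trivial. So $k = r(\overline{\si}_k) \in B$ for all $k \in K$, contradicting Lemma \ref{lem.closed}.
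\end{proof}

On the positive side, solution groups of systems of linear equations are always realizable.

\begin{lemma}\label{lem.equations}
Let $Z$ be a standard nonatomic probability space, $A$ a countable abelian group and $I$ a countable set. Let $\cK < L^0(Z,A)^I$ be the group of solutions $(v_i)_{i \in I}$ of countably many equations of the form
$$\prod_{j=1}^n \bigl\langle \eta_j(z) , v_{i_j}(S_j z) \bigr\rangle = 1 \quad\text{for a.e.\ $z \in Z$,}$$
where $S_j \in \Autmp(Z)$ and $\eta_j : Z \to \widehat{A}$ is Borel. Then $\cK$ is a W$^*$-centralizer group.
\end{lemma}
\begin{proof}
Put $\Omega = Z \times \widehat{A} \times \widehat{A}$ and encode $v \in L^0(Z,A)$ by the function $f(z,\chi,\chi') = \langle \chi,v(z)\rangle$. A function $f \in L^0(\Omega,\T)$ has this form if and only if it is invariant under a countable dense group of translations in the variable $\chi'$ and satisfies $f(z,\chi+\chi',\chi') = f(z,\chi,\chi') f(z,\chi',\chi)$ a.e. Moreover,
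$$\langle \eta(z),v(Sz)\rangle = f(Sz,\chi + \eta(z),\chi') \, f(Sz,\chi,\chi')^{-1} \; .$$
So $\cK$ is isomorphic with the group of solutions in $L^0(\Omega,\T)^I$ of countably many equations $\prod_j (f_{i_j} \circ g_j)^{\eps_j} = 1$, where $\eps_j = \pm 1$ and the $g_j$ preserve the measure on $\Omega$. We may view all $g_j$ as elements of a countably infinite group $\Lambda$ that acts ergodically on $\Omega$.

Let $\Sigma$ be the group generated by $\Lambda$ and letters $(t_i)_{i \in I}$, with one relation $\prod_j g_j^{-1} t_{i_j}^{\eps_j} g_j = e$ for each equation. It acts on $\Omega$ through the retraction $\Sigma \to \Lambda$ that kills all $t_i$. The formula $c(t_i,\cdot) = f_i$ identifies $\cK$ with the group of cocycles $c : \Sigma \times \Omega \to \T$ that are trivial on $\Lambda$.

Let $\Omega_1 = \Omega \times [0,1]^\Sigma$ be the product with the Bernoulli action. Then $Q = L^\infty(\Omega_1) \rtimes \Lambda$ is an irreducible subfactor of $M = L^\infty(\Omega_1) \rtimes \Sigma$. Since the action is free, $\Gal(M|Q)$ is the group of cocycles $\Sigma \times \Omega_1 \to \T$ that are trivial on $\Lambda$. Applying one mixing transformation of $[0,1]$ in every coordinate of $[0,1]^\Sigma$, we get an automorphism $\be$ of $M$. An element of $\Gal(M|Q)$ commutes with $\be$ if and only if its cocycle only depends on the variable in $\Omega$. The result now follows from Lemma \ref{lem.galois}(i).
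\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Fix a countable dense subgroup $D < B$, and choose Borel representatives so that evaluation at any point of $Y_2$ is a homomorphism $D \to \Z$. Consider the discrete group $A = D \oplus \bigoplus_\N \Z$ and the set $I = \N^{<\N}$ of finite sequences. We write the elements of $L^0(Y_2,A)^I$ as $v = (v_s)_{s \in I}$ with $v_s = (\gamma_s,(k_{s,i})_{i \in \N})$. When $\gamma_s$ is a constant function, we view it as an element of $D \subset K$ and put
$$k_s = \gamma_s + \sum_{i \in \N} k_{s,i} \in K \; .$$
This sum is finite at every point, and $k_s$ depends continuously on $v_s$.

For a tree $T \subset I$, let $\cK_T$ be the group of all $v$ such that every $\gamma_s$ is constant, $v_s = 0$ for $s \notin T$, and $k_{s,i} = k_{si}$ for all $s \in I$ and $i \in \N$. Here $si$ denotes concatenation. So $v$ is a $K$-valued flow on $T$ with sources $\gamma_s \in D$. These conditions can be written as countably many equations of the form in Lemma \ref{lem.equations}: we express constancy as invariance under an ergodic transformation, and we test equalities in countable abelian groups with countably many characters.

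Let $\cL_T < \cK_T$ be the closure of the subgroup of \emph{finite} flows, meaning that $v_s = 0$ for all but finitely many $s$. We define
$$G_T = \cL_T^\N \; .$$
The finite flows correspond bijectively to the finitely supported maps $\gamma : T \to D$, through the formula $k_s = \sum_{t \supseteq s} \gamma_t$. So the trees for which $\cL_T$ meets a given open set form an open set. Hence $T \mapsto G_T$ is a Borel map to the closed subgroups of $L^0(Y_2,A)^{I \times \N}$. This abelian group embeds as a closed subgroup of $\cU(\ell^2)$, because $L^0(Y_2,A)$ embeds into $L^0(Y_2 \times \widehat{A},\T)$.

First assume that $T$ has no infinite branch. We prove by induction on the rank of $T$ that $\cL_T = \cK_T$. Take $v \in \cK_T$. Replace $k_{\emptyset,i}$ and all $v_{is}$ by zero for $i > n$. As $n \to \infty$, the resulting flows converge to $v$. So we may assume that $v$ is nonzero on only finitely many of the subtrees $T_i = \{s \mid is \in T\}$. By the induction hypothesis, we can approximate the restriction of $v$ to each of them by a finite flow. Adjusting the finitely many nonzero $k_{\emptyset,i}$ accordingly, we approximate $v$ by a finite flow. So $G_T = \cK_T^\N$. By Lemma \ref{lem.equations} and Theorem \ref{thm.C}, $G_T$ is realizable.

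Next assume that $T$ has an infinite branch. Since $k_\emptyset \in D$ for every finite flow, $\rho(v) = k_\emptyset$ defines a continuous homomorphism $\rho : \cL_T \to B$. For $k \in B$, let $\iota(k) \in \cK_T$ be the flow without sources for which $k_s = k$ on the branch and $k_s = 0$ elsewhere. If $k \in D$, then $\iota(k)$ is the limit of the finite flows with a single source $k$ at the $n$-th vertex of the branch. So $\iota$ is a continuous homomorphism $B \to \cL_T$, and $\rho \circ \iota = \id$.

Suppose that $G_T \cong \Out M$ for a full II$_1$ factor $M$ with separable predual. For $n$ large enough, the $n$-th copy of $\cL_T$ lies in the neighborhood given by Theorem \ref{thm.D}. So $\iota$, viewed as a map to this copy, lifts to a continuous homomorphism $\si : B \to \Gal(M|Q)$. Let $r$ be the composition of $\Gal(M|Q) \to \Out M$, the $n$-th coordinate projection and $\rho$. Then $r \circ \si = \id$, contradicting Proposition \ref{prop.no-retract}. So $G_T$ is not realizable.

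The last statement of the theorem follows because the set of trees without infinite branches is not analytic \cite[Section 27.A]{Kec95}.
\end{proof}

\begin{remark}\label{rem.exotic}
Lemma \ref{lem.chains} also gives the example announced in Remark \ref{rem.E}(iii). Let $M = L^\infty(X) \rtimes \F_2$ be the full II$_1$ factor of a Bernoulli action. Define $Y$ as above, using the presentation of $\F_2$ without relations, so that $Y$ is a forest. Every $c \in C^1$ gives the automorphism of $M$ associated with the cocycle $(-1)^c$. The resulting continuous homomorphism $C^1 \to \Out M$ is trivial on $d(C^0)$. By weak mixing, it is nontrivial on the constant cochain $1$. Since a forest carries no nontrivial cycles, Lemma \ref{lem.chains} implies that every continuous unitary representation of $C^1$ that is trivial on $d(C^0)$ is trivial. So $\Out M$ has no faithful continuous unitary representation.
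\end{remark}

\begin{thebibliography}{CIOS23}\setlength{\itemsep}{-1mm} \small

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe and A. Valette, Kazhdan's property (T). Cambridge University Press, Cambridge, 2008.

\bibitem[CDD22]{CDD22} I. Chifan, M. Davis and D. Drimbe, Rigidity for von Neumann algebras of graph product groups. I. Structure of automorphisms. arXiv:2209.12996.

\bibitem[CIOS21]{CIOS21} I. Chifan, A. Ioana, D. Osin and B. Sun, Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity. {\it Ann. of Math.} {\bf 198} (2023), 1261-1303.

\bibitem[CIOS23]{CIOS23} I. Chifan, A. Ioana, D. Osin and B. Sun, Wreath-like products of groups and their von Neumann algebras II: outer automorphisms. arXiv:2304.07457.

\bibitem[Con75]{Con75} A. Connes, Classification of injective factors. {\it Ann. of Math.} {\bf 104} (1976), 73-115.

\bibitem[DGO11]{DGO11} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. {\it Mem. Amer. Math. Soc.} {\bf 245} (2017), no.\ 1156.

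\bibitem[DOT17]{DOT17} M. De Chiffre, N. Ozawa and A. Thom, Operator algebraic approach to inverse and stability theorems for amenable groups. {\it Mathematika} {\bf 65} (2019), 98-118.

\bibitem[Dep10]{Dep10} S. Deprez, Explicit examples of equivalence relations and II$_1$ factors with prescribed fundamental group and outer automorphism group. {\it Trans. Amer. Math. Soc.} {\bf 367} (2015), 6837-6876.

\bibitem[FV07]{FV07} S. Falgui\`{e}res and S. Vaes, Every compact group arises as the outer automorphism group of a II$_1$ factor. {\it J. Funct. Anal.} {\bf 254} (2008), 2317-2328.

\bibitem[Fur09]{Fur09} A. Furman, A survey of measured group theory. arXiv:0901.0678.

\bibitem[GH15]{GH15} W.T. Gowers and O. Hatami, Inverse and stability theorems for approximate representations of finite groups. {\it Sb. Math.} {\bf 208} (2017), 1784-1817.

\bibitem[Gro52]{Gro52} A. Grothendieck, Crit\`{e}res de compacit\'{e} dans les espaces fonctionnels g\'{e}n\'{e}raux. {\it Amer. J. Math.} {\bf 74} (1952), 168-186.

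\bibitem[HS90]{HS90} U. Haagerup and E. St{\o}rmer, Equivalence of normal states on von Neumann algebras and the flow of weights. {\it Adv. Math.} {\bf 83} (1990), 180-262.

\bibitem[Ioa12]{Ioa12} A. Ioana, Cartan subalgebras of amalgamated free product II$_1$ factors. {\it Ann. Sci. \'{E}c. Norm. Sup\'{e}r.} {\bf 48} (2015), 71-130.

\bibitem[IPP05]{IPP05} A. Ioana, J. Peterson and S. Popa, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups. {\it Acta Math.} {\bf 200} (2008), 85-153.

\bibitem[Kec95]{Kec95} A.S. Kechris, Classical descriptive set theory. {\it Grad. Texts in Math.} {\bf 156}, Springer, New York, 1995.

\bibitem[KST99]{KST99} A.S. Kechris, S. Solecki and S. Todorcevic, Borel chromatic numbers. {\it Adv. Math.} {\bf 141} (1999), 1-44.

\bibitem[Kwa73]{Kwa73} S. Kwapie\'{n}, On the form of a linear operator in the space of all measurable functions. {\it Bull. Acad. Polon. Sci.} {\bf 21} (1973), 951-954.

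\bibitem[NV26]{NV26} S. Novac and S. Vaes, Outer automorphism groups of III$_1$ factors. arXiv:2612.03926.

\bibitem[PV06]{PV06} S. Popa and S. Vaes, Strong rigidity of generalized Bernoulli actions and computations of their symmetry groups. {\it Adv. Math.} {\bf 217} (2008), 833-872.

\bibitem[PV21]{PV21} S. Popa and S. Vaes, W$^*$-rigidity paradigms for embeddings of II$_1$ factors. {\it Commun. Math. Phys.} {\bf 395} (2022), 907-961.

\bibitem[RN67]{RN67} C. Ryll-Nardzewski, On fixed points of semigroups of endomorphisms of linear spaces. In {\it Proc. Fifth Berkeley Sympos. Math. Statist. and Probability}, Vol.\ II, Part 1, 1967, pp.\ 55-61.

\bibitem[Sol14]{Sol14} S. Solecki, Unitary representations of the groups of measurable and continuous functions with values in the circle. {\it J. Funct. Anal.} {\bf 267} (2014), 3105-3124.

\bibitem[Vae07]{Vae07} S. Vaes, Explicit computations of all finite index bimodules for a family of II$_1$ factors. {\it Ann. Sci. \'{E}c. Norm. Sup\'{e}r.} {\bf 41} (2008), 743-788.

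\bibitem[Vae24]{Vae24} S. Vaes, Every locally compact group is the outer automorphism group of a II$_1$ factor. arXiv:2403.20299.

\bibitem[Yan25]{Yan25} Z. Yang, On von Neumann algebras generated by free Poisson random weights. arXiv:2504.03087.

\bibitem[Zim84]{Zim84} R.J. Zimmer, Ergodic theory and semisimple groups. {\it Monogr. Math.} {\bf 81}, Birkh\"{a}user, Basel, 1984.

\end{thebibliography}
\end{document}
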